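\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}
\usepackage[ruled,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\far}{\mathrm{far}}
\newcommand{\core}{\mathrm{core}}
\newcommand{\A}{\mathcal{A}}

\title{Optimal Fault-Tolerant $(k,k-1)$-Spanners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Popova and Tzalik determined the size of fault-tolerant $(k,k-1)$-spanners for edge faults in multigraphs. We do the same for vertex faults, and for edge faults in simple graphs.

Our first main result is that every $n$-vertex graph has an $f$ vertex fault-tolerant $(k,k-1)$-spanner with $O(f^{1-1/k}n^{1+1/k})$ edges, where the hidden constant is absolute. The best previous bound was $O(k^3fn^{1+1/k})$.

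Our second main result is that for $k\ge3$, every simple graph has an $f$ edge fault-tolerant $(k,k-1)$-spanner with $O\big(k^3(f^{\frac12-\frac1{2k}}n^{1+1/k}+fn)\big)$ edges. This proves a conjecture of Popova and Tzalik in a stronger form. For even $k\ge4$ the bound is new even for multiplicative $(2k-1)$-spanners, where it disproves a conjecture of Bodwin, Dinitz and Robelle.

Under the girth conjecture the first bound is optimal, and the second is optimal for every fixed $k$.
\end{abstract}

\section{Introduction}

Throughout, $G=(V,E)$ is an undirected graph with $n$ vertices. A spanner \cite{PS89} gives up some accuracy of distances in return for sparsity. The basic tradeoff, due to Alth\"ofer et al.\ \cite{ADDJS93}, is stretch $2k-1$ with $O(n^{1+1/k})$ edges. Baswana et al.\ \cite{BKMP10} showed that in unweighted graphs, with nearly the same size, only one edge of a path has to pay $2k-1$, while the others pay $k$ each. We study this guarantee when parts of the graph may fail.

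\begin{definition}[Fault-tolerant $(\alpha,\beta)$-spanner]
A subgraph $H\subseteq G$ is an $f$-VFT (resp.\ $f$-EFT) $(\alpha,\beta)$-spanner if for every set $F$ of at most $f$ vertices (resp.\ edges) and all vertices $u,v$ of $G-F$,
\[
\dist_{H-F}(u,v)\le\alpha\cdot\dist_{G-F}(u,v)+\beta .
\]
A $(t,0)$-spanner is called a (multiplicative) $t$-spanner.
\end{definition}

A $(k,k-1)$-spanner is in particular a $(2k-1)$-spanner, so the lower bounds of Bodwin, Dinitz, Parter and Vassilevska Williams \cite{BDPW18} apply to it. They assume the girth conjecture of Erd\H{o}s, which is known for $k=2,3,5$. For $f\le n$, vertex faults require $\Omega(f^{1-1/k}n^{1+1/k})$ edges. Edge faults in simple graphs require $\Omega(f^{\frac12-\frac1{2k}}n^{1+1/k}+fn)$ edges for $k\ge3$ (the second term is folklore), and $\Omega(f^{1/2}n^{3/2})$ edges for $k=2$. The question is whether the stronger stretch guarantee costs anything beyond these bounds.

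Early constructions \cite{BCPS15,DK11} had a much larger dependence on $f$. Popova and Tzalik \cite{PT26} obtained $f$-EFT $(k,k-1)$-spanners with $O(fn^{1+1/k})$ edges, which is tight for multigraphs. Parter, Popova and Tzalik \cite{PPT26} then obtained $f$-VFT $(k,k-1)$-spanners with $O(k^3fn^{1+1/k})$ edges. Our first main result removes the remaining factor $k^3f^{1/k}$.

\begin{theorem}\label{thm:vft}
Let $G$ be an unweighted graph, $k\ge2$ and $f\ge1$.
\begin{enumerate}
\item \textbf{Existence.} $G$ has an $f$-VFT $(k,k-1)$-spanner with $O(f^{1-1/k}n^{1+1/k})$ edges.
\item \textbf{Construction.} One with $O(k^2f^{1-1/k}n^{1+1/k})$ edges can be computed deterministically in time $n^{O(k)}$.
\end{enumerate}
\end{theorem}

Our second main result is about edge faults in simple graphs. For multiplicative spanners, Bodwin, Dinitz and Robelle \cite{BDR22} proved the bounds $O_k(f^{\frac12-\frac1{2k}}n^{1+1/k}+fn)$ for odd $k$ and $O_k(f^{1/2}n^{1+1/k}+fn)$ for even $k$. Popova and Tzalik conjectured that $(k,k-1)$-spanners lose at most a factor $f^{1/k}$ against these bounds, and asked whether any loss is needed. None is, and for even $k\ge4$ the multiplicative bound itself can be improved.

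\begin{theorem}\label{thm:eft}
Let $G$ be a simple unweighted graph, $k\ge3$ and $f\ge1$.
\begin{enumerate}
\item \textbf{Existence.} $G$ has an $f$-EFT $(k,k-1)$-spanner with $O\big(k^3(f^{\frac12-\frac1{2k}}n^{1+1/k}+fn)\big)$ edges.
\item \textbf{Construction.} The same bound, with $k^{O(1)}$ in place of $k^3$, is achievable in polynomial time.
\end{enumerate}
For $k=2$ both statements hold with $O(f^{1/2}n^{3/2})$ edges.
\end{theorem}

The multiplicative part of the proof allows weights.

\begin{theorem}\label{thm:mult}
For $k\ge3$ and $f\ge1$, every simple weighted graph has an $f$-EFT $(2k-1)$-spanner with $O\big(k^3(f^{\frac12-\frac1{2k}}n^{1+1/k}+fn)\big)$ edges.
\end{theorem}

The main open problem of \cite{BDR22} was the gap for even $k$, and it was conjectured there that $\Omega(f^{1/2}n^{1+1/k})$ edges are necessary. Theorem~\ref{thm:mult} closes the gap in the other direction. It refutes the conjecture unconditionally for every even $k\ge4$, for instance at $f=\lceil n^{1/k}\rceil$.

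\begin{table}[h]
\centering
\begin{tabular}{llll}
\toprule
Faults & Stretch & Previous bound & This paper\\
\midrule
vertices & $(k,k-1)$ & $fn^{1+1/k}$ \cite{PPT26} & $f^{1-\frac1k}n^{1+1/k}$\\
edges & $(k,k-1)$ & $fn^{1+1/k}$ \cite{PT26} & $f^{\frac12-\frac1{2k}}n^{1+1/k}+fn$\\
edges & $(2k-1,0)$, $k$ even & $f^{\frac12}n^{1+1/k}+fn$ \cite{BDR22} & $f^{\frac12-\frac1{2k}}n^{1+1/k}+fn$\\
\bottomrule
\end{tabular}
\caption{Size bounds for simple graphs and fixed $k\ge3$. The last column matches \cite{BDPW18}.}
\end{table}

\subsection{Technical Overview}

\paragraph{Vertex Faults.}
The constructions of \cite{PT26,PPT26} greedily add $2$-paths, and produce $2\to2k$ spanners: pairs at distance $2$ get distance at most $2k$. If vertices are sampled at rate about $1/f$, as in \cite{DK11,BP19}, a $2$-path is $f$ times less likely to survive than an edge. We avoid this loss by adding single edges only. As in \cite{BKMP10}, replacement paths hop between representatives of the vertices of the original path. Our representatives are random, and an edge is added when some fault set is likely to separate the representatives of its endpoints.

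A representative lies on a random path that is well spread with respect to vertex sampling. Related path systems, which grow by prepending an edge to surviving paths and which tolerate random faults, appear in \cite{PPT26}. Our three cases are fault-tolerant forms of the greedy clustering, lateral clustering and distance reduction steps of \cite{PT26}. No factor of $k$ is lost because all levels of a cluster are created at once.

\paragraph{Edge Faults.}
From \cite{BDR22} we take the observation that, after cleaning, a pair of vertices can be newly joined by a short path only $O(kf)$ times. When degrees are about $D$, it makes balls grow by a factor of about $D^2/f$ every two steps. This gives the right bound for odd radii. For even radii we show that most added edges have an endpoint whose $2$-ball has size about $D^2/\sqrt f$. Otherwise both inner vertices of a typical $3$-path could be replaced in many more than $\sqrt f$ ways, which would give too many $3$-paths between one pair.

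For $(k,k-1)$-spanners we run the path-greedy algorithm of \cite{PT26}, but process together all paths with the same second vertex. In this order the balls around the first and third vertices grow early enough to be used. For odd $k$ we get a $2\to2k$ spanner. For even $k$ we get only $2\to2k+2$, and recover the loss on paths with three and four edges.

\subsection{Organization of the Paper}
Section~\ref{sec:clusters} develops clusters under vertex faults, and Section~\ref{sec:vft} proves the existence part of Theorem~\ref{thm:vft}. Section~\ref{sec:eft}, which can be read independently, proves Theorem~\ref{thm:mult} and the existence part of Theorem~\ref{thm:eft}. The efficient constructions are in Appendix~\ref{app:poly}.

\subsection{Notations}
Graphs are simple; parallel edges make no difference under vertex faults. Distances count edges unless we say otherwise, and $B_H(v,j)$ is the set of vertices within distance $j$ of $v$ in $H$. We put $\dist_{H-F}(a,b)=\infty$ if $a$ or $b$ belongs to $F$. Constants in $O(\cdot)$ are absolute. We assume $f\le n$, since otherwise $H=G$ satisfies all the theorems.

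\section{Clustering Under Vertex Faults}\label{sec:clusters}

Set
\[
p=\frac1{2f},\qquad \Lambda=100\,(n/f)^{1/k},\qquad R=\lfloor k/2\rfloor,\qquad R'=k-1-R\in\{R-1,R\}.
\]
Let $U\subseteq V$ contain each vertex independently with probability $p$. A fixed set of at most $f$ vertices is disjoint from $U$ with probability at least $1/2$. A path \emph{survives} if all its vertices, except possibly the first, lie in $U$. For a family $\A$ of paths, $\sigma(\A)$ is the probability that some member survives.

\begin{definition}[Clusters]
An \emph{$h$-cluster} at $v$ in $H$ is a random path $W=(W_0,\dots,W_h)$ in $H$ with $W_0=v$, such that for every $0\le j\le h$ and every family $\A$ of $j$-edge paths from $v$ to a common endpoint,
\begin{equation}\label{eq:cluster}
\Pr[(W_0,\dots,W_j)\in\A]\le\Lambda^{-j}\sigma(\A).
\end{equation}
\end{definition}

Condition \eqref{eq:cluster} is automatic for $j=0$. A prefix of a cluster is a cluster, and adding edges to $H$ preserves clusters.

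\begin{observation}\label{obs:avoid}
If $v\notin F$ and $|F|\le2f$, a cluster at $v$ meets $F$ with probability at most $1/99$.
\end{observation}
\begin{proof}
For $a\ne v$ and $j\ge1$, applying \eqref{eq:cluster} to all $j$-edge paths from $v$ to $a$ gives $\Pr[W_j=a]\le p\Lambda^{-j}$. The sum over $a\in F$ and $j\ge1$ is at most $2fp/(\Lambda-1)$.
\end{proof}

\subsection{Lateral Clustering}

A vertex that is repeatedly far from the clusters of its neighbors acquires a cluster of its own.

\begin{lemma}\label{lem:lateral}
Let $h\ge1$ and $M=\lceil40f\Lambda\rceil$. Suppose edges $vu_1,\dots,vu_M$ are added to a growing graph $H$ in this order, and let $H^i$ be the graph just before $vu_i$ is added. Suppose that for each $i$ there are an $(h-1)$-cluster $W^i$ at $u_i$ in $H^i$ and a set $F_i\subseteq V\setminus\{v,u_i\}$ with $|F_i|\le f$ such that, with probability at least $1/10$,
\[
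W^i\text{ avoids }F_i\cup\{v\}\qquad\text{and}\qquad\dist_{H^i-F_i}(v,W^i_{h-1})>h .
\]
Then $v$ has an $h$-cluster once $vu_M$ is added.
\end{lemma}
\begin{proof}
Call an outcome of $W^i$ \emph{useful} if it has the two displayed properties. A useful path lies in $H^i-F_i$, so the triangle inequality gives
\begin{equation}\label{eq:prefix}
\dist_{H^i-F_i}(v,W^i_{j-1})>j\qquad(1\le j\le h).
\end{equation}
To draw $W$, choose $i$ uniformly, draw $W^i$ conditioned on being useful, and prepend $v$.

Fix $1\le j\le h$ and a family $\A$ of $j$-edge paths from $v$ to $a$. We may assume that each member is a prefix of $W$ with positive probability. Let $\A_i$ consist of the members with second vertex $u_i$, with $v$ removed. Then
\[
\Pr[(W_0,\dots,W_j)\in\A]\le\frac{10}M\,\Lambda^{1-j}\sum_i\sigma(\A_i).
\]
Let $E_i$ be the event that $u_i\in U$, some member of $\A_i$ survives, and $U\cap F_i=\emptyset$. These three conditions depend on disjoint sets of vertices, so $\Pr[E_i]\ge p\,\sigma(\A_i)/2$.

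The events $E_i$ are pairwise disjoint. Indeed, if $E_{i'}$ and $E_i$ hold with $i'<i$, then $H^i$ contains a $j$-edge path from $v$ to $a$ inside $U\cup\{v\}$. This path avoids $F_i$, which contradicts \eqref{eq:prefix} because $\A_i\neq\emptyset$.

Each $E_i$ implies that a member of $\A$ survives. Hence $\sum_i\sigma(\A_i)\le4f\sigma(\A)$, and \eqref{eq:cluster} follows.
\end{proof}

\subsection{Greedy Clustering}

The next lemma adapts the last-edge argument of \cite{PT26} to the sampled graphs of \cite{BP19}.

\begin{lemma}\label{lem:core}
Let $e_i=u_iv_i$, for $1\le i\le t$, be edges, and let $J^i$ be the graph formed by $e_1,\dots,e_{i-1}$. Suppose that for each $i$, the vertex $u_i$ has no $R$-cluster in $J^i$, and $\dist_{J^i-F_i}(u_i,v_i)>k$ for some $F_i\subseteq V\setminus\{u_i,v_i\}$ with $|F_i|\le f$. Then $t=O(f\Lambda n)$.
\end{lemma}
\begin{proof}
For $X\subseteq V$, let $J(X)$ consist of the edges $e_i$ with $u_i,v_i\in X$ and $F_i\cap X=\emptyset$, and let $J^i(X)=J(X)\cap J^i$. The graph $J(X)$ has girth greater than $k+1>2R$, since the last edge of a shorter cycle would violate the distance assumption. Put $q=\lceil8\Lambda\rceil+1$. The \emph{core} of a graph is its largest subgraph of minimum degree at least $q$. We claim that
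\begin{equation}\label{eq:core}
\Pr[u_i\in\core(J^i(U))\mid u_i\in U]<1/8 .
\end{equation}
Suppose not. Draw $U$ conditioned on $u_i\in\core(J^i(U))$, and let $W$ be a non-backtracking random walk of $R$ steps from $u_i$ in this core. By the girth bound, $W$ is a path, and for $j\le R$ distinct $j$-step walks have distinct endpoints. Let $\A$ be a family of $j$-edge paths from $u_i$ with a common endpoint, where $1\le j\le R$. Given $U$, the prefix of $W$ lies in $\A$ with probability at most $(8\Lambda)^{-j}$, and with probability $0$ if no member of $\A$ survives. Under our conditioning, some member survives with probability at most $8\sigma(\A)$. Thus $W$ is an $R$-cluster at $u_i$ in $J^i$, a contradiction.

Call $e_i$ \emph{counted} if $e_i\in J(U)$ and $u_i\notin\core(J^i(U\setminus\{v_i\}))$. Condition on $u_i,v_i\in U$. The first requirement holds with probability at least $1/2$. The set $U\setminus\{v_i\}$ is distributed as $U$ given $u_i\in U$ and $v_i\notin U$, so by \eqref{eq:core} the second requirement fails with probability at most $\frac{1/8}{1-p}\le\frac14$. Hence each edge is counted with probability at least $p^2/4$.

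The counted edges contain no subgraph of minimum degree $q+1$. Otherwise, let $e_i$ be the last edge of such a subgraph, and delete the vertex $v_i$. What remains has minimum degree at least $q$, contains $u_i$, and lies in $J^i(U\setminus\{v_i\})$, so $e_i$ is not counted. Therefore at most $q|U|$ edges are counted. Taking expectations gives $tp^2/4\le qpn$, that is, $t\le8qfn$.
\end{proof}

\section{Analysis of the Greedy VFT Algorithm}\label{sec:vft}

The algorithm keeps a set of \emph{clustered} vertices, each with a fixed $R$-cluster. For $j\in\{R',R\}$, the \emph{representative} $v[j]$ is the random vertex $W_j$ if $v$ is clustered with cluster $W$, and is $v$ itself otherwise. Representatives of different vertices are drawn independently. For an ordered pair $(u,v)$ with $uv\in E$, and for $F\subseteq V\setminus\{u,v\}$, let
\[
\far(u,v,F)=\Pr\big[\dist_{H-F}(u[R'],v[R])>k\big].
\]

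\begin{algorithm}[h]
\caption{\textsc{Greedy VFT $(k,k-1)$-Spanner}$(G,k,f)$}\label{alg:vft}
$H\gets(V,\emptyset)$, and all vertices are unclustered\;
\While{some $(u,v)$ and $F$ with $|F|\le f$ have $\far(u,v,F)>1/4$}{
add $uv$ to $H$\;
mark as clustered each unclustered vertex that has an $R$-cluster in $H$, and fix one such cluster permanently\;
}
\Return{$H$}\;
\end{algorithm}

If $uv\in H$, then $\far(u,v,F)\le2/99$ by Observation~\ref{obs:avoid} and $R'+1+R=k$. So no edge is added twice, and the algorithm terminates.

\begin{lemma}[Stretch]\label{lem:vft-stretch}
The output is an $f$-VFT $(k,k-1)$-spanner.
\end{lemma}
\begin{proof}
Fix $F$ and a path $(v_0,\dots,v_d)$ in $G-F$. Let $a_i=v_i[R']$ for even $i$ and $a_i=v_i[R]$ for odd $i$. By the stopping condition, $\dist_{H-F}(a_i,a_{i+1})>k$ has probability at most $1/4$.

Let $A_i=B_{H-F}(v_0,R'+ki)$. We show by induction that $\Pr[a_i\in A_i]\ge1/2$. For $i=0$ this follows from Observation~\ref{obs:avoid}. Every vertex of $A_i$ is at distance more than $k$ from every vertex outside $A_{i+1}$. By independence,
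\[
\Pr[a_i\in A_i]\cdot\Pr[a_{i+1}\notin A_{i+1}]\le1/4,
\]
which gives the inductive step.

Finally, $\dist_{H-F}(a_d,v_d)\le R$ with probability at least $98/99$. Some outcome of $a_d$ therefore has this property and lies in $A_d$. Hence $\dist_{H-F}(v_0,v_d)\le R'+kd+R=kd+k-1$.
\end{proof}

For the size bound we use only that each added edge has $\far(u,v,F)>1/8$. The slack is needed in Appendix~\ref{app:poly}. We classify an edge by how many of its endpoints are clustered when it is added.

\begin{lemma}\label{lem:one}
At most $O(f\Lambda n)$ added edges have exactly one clustered endpoint.
\end{lemma}
\begin{proof}
Call the unclustered endpoint $v$, and let $W$ be the cluster of the other endpoint. For some $i\in\{R',R\}$ we have $\dist_{H-F}(v,W_i)>k$ with probability more than $1/8$. With probability more than $1/8-1/99>1/10$, the path $W$ also avoids $F\cup\{v\}$. Since $R-1\le i\le k-1$, in that case
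\[
\dist_{H-F}(v,W_{R-1})>k-(i-R+1)\ge R .
\]
By Lemma~\ref{lem:lateral} with $h=R$, the vertex $v$ is clustered after at most $\lceil40f\Lambda\rceil$ such edges.
\end{proof}

\begin{lemma}\label{lem:two}
At most $O(f\Lambda n)$ added edges have two clustered endpoints.
\end{lemma}
\begin{proof}
Let $\Psi(H)$ be the expected number of pairs $(a,b)\in U\times U$ with $\dist_{H[U]}(a,b)\le k$. It never decreases. Since $pn\ge1/2$, it is at most $\mathbb E|U|^2\le3p^2n^2$.

Suppose $uv$ is about to be added because of $F$. Let $Z$ be the set of pairs $(a,b)$ with $\dist_{H-F}(a,b)>k$. Let $\A_a$ be the family of $R'$-edge paths from $u$ to $a$ in $H-F$, and $\mathcal B_b$ the family of $R$-edge paths from $v$ to $b$ in $H-F$. With probability more than $1/8-2/99>1/10$, both clusters avoid $F$ and $(u[R'],v[R])\in Z$. By \eqref{eq:cluster},
\[
\sum_{(a,b)\in Z}\sigma(\A_a)\,\sigma(\mathcal B_b)\ge\Lambda^{k-1}/10 .
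\]
For $(a,b)\in Z$, consider the event that $u,v\in U$, a member of $\A_a$ survives, a member of $\mathcal B_b$ survives, and $U\cap F=\emptyset$. The first three conditions are increasing events and do not depend on $U\cap F$. Harris's inequality \cite{Har60} says that increasing events in a product measure are nonnegatively correlated. So our event has probability at least $p^2\sigma(\A_a)\sigma(\mathcal B_b)/2$.

On this event, $\dist_{H[U]}(a,b)$ exceeds $k$ before the addition and is at most $R'+1+R=k$ after it. Thus $\Psi$ grows by at least $p^2\Lambda^{k-1}/20$. The number of such additions is at most $60n^2/\Lambda^{k-1}\le60f\Lambda n$, because $\Lambda^k\ge n/f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vft}(1)]
An added edge $uv$ with no clustered endpoint has $\dist_{H-F}(u,v)>k$, and $u$ has no $R$-cluster at that time. Lemma~\ref{lem:core} bounds the number of these edges by $O(f\Lambda n)$. With Lemmas~\ref{lem:one} and~\ref{lem:two}, we get $|E(H)|=O(f\Lambda n)=O(f^{1-1/k}n^{1+1/k})$. Lemma~\ref{lem:vft-stretch} gives the stretch.
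\end{proof}

\section{Edge Faults in Simple Graphs}\label{sec:eft}

\subsection{Ball Growing in Clean Sequences}

We consider sequences of edge-disjoint paths $P_1,\dots,P_t$ in $G$, with edge sets $F_1,\dots,F_t$ of size at most $f$. Write
\[
H_s=\Big(V,\ \bigcup_{s'<s}E(P_{s'})\Big),\qquad K_s=H_s-F_s .
\]
Our hypotheses will be lower bounds on distances in $K_s$, and these are inherited by subsequences.

The sequence is \emph{clean} if each edge of its paths lies in at most $2f$ of the sets $F_s$. At most $t/2$ edges violate this, and each is on a single path. Deleting those paths leaves a clean subsequence of at least half the length. From now on all sequences are clean.

An index $s$ is \emph{$\ell$-new} for a pair $(a,b)$ if $\dist_{H_{s+1}}(a,b)\le\ell<\dist_{K_s}(a,b)$. The cleaning step and the next lemma follow \cite{BDR22}.

\begin{lemma}\label{lem:new}
For $\ell\ge1$, at most $3\ell f$ indices are $\ell$-new for any given pair.
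\end{lemma}
\begin{proof}
The first such index $s_0$ provides a path $\pi\subseteq H_{s_0+1}$ of length at most $\ell$ between the pair. For each later such index $s$, the set $F_s$ must meet $\pi$. This allows at most $2\ell f$ later indices.
\end{proof}

Except in the last paragraph of this section, $k\ge3$. Set
\[
D=\big\lceil\sqrt{6k}\,f^{\frac12-\frac1{2k}}n^{1/k}\big\rceil+4kf,\qquad Q=\frac D{\sqrt{6kf}},\qquad S_j=\frac D{240}\,Q^{j-1}.
\]
Then $Q\ge1$ and $Q^k\ge n/\sqrt f$.

\begin{definition}[Rich vertices]
For $1\le j\le k$, a vertex $v$ is \emph{$j$-rich at time $s$} if $|B_{H_s-F}(v,j)|\ge S_j$ for every edge set $F$ with $|F|\le(k+1-j)f$.
\end{definition}

Such a vertex stays $j$-rich at later times, and satisfies $|B_{K_s}(v,j)|\ge S_j$. A vertex of degree at least $D$ in $H_s$ is $1$-rich. Each path through a vertex raises its degree, so
\begin{equation}\label{eq:deg}
\text{for all but $nD$ indices $s$, every vertex of $P_s$ has degree at least $D$ in $H_s$.}
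\end{equation}

\begin{lemma}[Global counting]\label{lem:global}
Let $i+j\ge k-1$ and $\ell\le3k$. Only $O(nD)$ indices are $\ell$-new for at least $S_iS_j$ pairs each.
\end{lemma}
\begin{proof}
We have $Q^{k-1}\ge n/(Q\sqrt f)\ge n/D$. Hence
\[
240^2S_iS_j\ge D^2Q^{k-3}=6kfQ^{k-1}\ge6kfn/D .
\]
By Lemma~\ref{lem:new}, the number of indices in question is at most $9kfn^2/(S_iS_j)=O(nD)$.
\end{proof}

\begin{lemma}[Two-step growth]\label{lem:growth}
Let $1\le j\le k-2$, let $b$ be a vertex, and let $T$ be a set of $D^2$ indices smaller than $\tau$. Suppose that for each $s\in T$ there is a path $(b,m_s,z_s)$ such that
\begin{itemize}
\item $bm_s\in H_s$ and $m_sz_s\in P_s$;
\item $z_s$ is $j$-rich at time $s$, and $\dist_{K_s}(b,z_s)>2j+2$.
\end{itemize}
If no vertex equals $m_s$ for more than $D$ indices $s\in T$, then $b$ is $(j+2)$-rich at time $\tau$.
\end{lemma}
\begin{proof}
Let $|F|\le(k-1-j)f$. An edge lies on at most $D$ of the paths $(b,m_s,z_s)$, so at least $D^2-kfD\ge D^2/2$ of them avoid $F$. For each such $s$, the set $A_s=B_{H_s-(F\cup F_s)}(z_s,j)$ has size at least $S_j$ and lies in $B_{H_\tau-F}(b,j+2)$.

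For $a\in A_s$ we have $\dist_{K_s}(b,a)>j+2$, so $s$ is $(j+2)$-new for $(b,a)$. By Lemma~\ref{lem:new}, a vertex belongs to at most $3kf$ of the sets $A_s$. Therefore $|B_{H_\tau-F}(b,j+2)|\ge D^2S_j/(6kf)=S_{j+2}$.
\end{proof}

\subsection{Multiplicative Spanners}

We analyze the FT-greedy algorithm of \cite{BDPW18}. It scans the edges by nondecreasing weight, and adds $uv$ if some set $F$ of at most $f$ edges makes the weighted distance from $u$ to $v$ in $H-F$ larger than $(2k-1)w(uv)$. Its output is an $f$-EFT $(2k-1)$-spanner. No earlier edge is heavier than $uv$, so the unweighted distance in $H-F$ is at least $2k$.

It is therefore enough to bound the length $t$ of a clean sequence in which each $P_s$ is a single edge whose endpoints are at distance at least $2k$ in $K_s$. The following lemma is the source of the improvement for even $k$.

\begin{lemma}\label{lem:2rich}
For all but $t/10+3nD$ indices $s$, some endpoint of $P_s$ is $2$-rich at time $s$.
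\end{lemma}
\begin{proof}
Let $I$ be the set of indices for which neither endpoint is $2$-rich. For a vertex $v$ on an edge indexed by $I$, let $\tau(v)$ be the last index in $I$ of an edge at $v$. Choose $F(v)$ with $|F(v)|\le(k-1)f$ such that
\[
C(v)=B_{H_{\tau(v)}-F(v)}(v,2)\qquad\text{has size less than }S_2 .
\]
Remove from $I$ all indices $\tau(v)$, all indices of edges in the sets $F(v)$, and the exceptions in \eqref{eq:deg}. This removes at most $3nD$ indices. Call the remaining set $I'$.

For $s\in I'$, fix an orientation $P_s=(u,v)$. Count the walks $(a,u,v,b)$ with
\[
au\in K_s-F(v)\qquad\text{and}\qquad vb\in K_s-F(u).
\]
There are at least $(D-kf)^2\ge D^2/4$ of them. Each has $a\in C(v)$ and $b\in C(u)$. Moreover $\dist_{K_s}(a,b)\ge2k-2>3$, so $s$ is $3$-new for $(a,b)$. This is where $k\ge3$ is needed.

Fix $(a,b)$. Let $w_{ab}$ be the number of counted walks from $a$ to $b$, over all $s\in I'$. Let $\lambda_{ab}$ and $\mu_{ab}$ be the numbers of distinct second and third vertices on these walks. Lemma~\ref{lem:new} gives $w_{ab}\le9f$, and simplicity gives $w_{ab}\le\lambda_{ab}\mu_{ab}$. Hence
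\[
w_{ab}\le\sqrt{9f\lambda_{ab}\mu_{ab}}\le\tfrac32\sqrt f\,(\lambda_{ab}+\mu_{ab}).
\]
The sum $\sum_{a,b}\mu_{ab}$ counts triples $(a,v,b)$ in which $a\in C(v)$ and $vb$ is an edge of the sequence. It is therefore at most $2tS_2$, and so is $\sum_{a,b}\lambda_{ab}$. Thus $|I'|D^2/4\le6\sqrt f\,tS_2$. Since $S_2\le D^2/(240\sqrt f)$, we get $|I'|\le t/10$.
\end{proof}

Next we choose on each edge an endpoint whose balls grow in time. Split the edges at each vertex, in order of index, into consecutive \emph{batches} of size $L=40kD$, the last possibly shorter. There are at most $2t/L+n$ batches. A batch \emph{ends} at its largest index. Name the endpoints of $P_s$ as $m_s$ and $x_s$, so that the batch of $m_s$ containing $P_s$ ends no later than the batch of $x_s$ containing it.

\begin{lemma}\label{lem:batch}
For $1\le j\le k-2$, let $I_j$ be the set of indices $s$ such that $x_s$ is $j$-rich but not $(j+2)$-rich at time $s$. Then $|I_j|\le t/(10k)+O(knD)$.
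\end{lemma}
\begin{proof}
In each batch of each vertex $m$, discard the last $2D$ indices $s\in I_j$ with $m_s=m$, or all of them if there are fewer. This discards at most $t/(10k)+2nD$ indices.

Let $s$ be a remaining index. Its batch at $m_s$ contains $2D$ later indices $s'\in I_j$ with $m_{s'}=m_s$. At most $2f\le D$ of them have $P_s\in F_{s'}$. Choose $D$ of the others, and call them the \emph{helpers} of $s$. Each helper $s'$ satisfies
\[
\dist_{K_{s'}}(x_s,x_{s'})\ge2k-1>2j+2 .
\]
Suppose a vertex $b$ equals $x_s$ for more than $D+L$ remaining indices, and let $\tau$ be the last of them. The first $D$ of them lie in batches of $b$ that end before $\tau$. By the naming of the endpoints, all their helpers precede $\tau$. These $D$ indices have distinct vertices $m_s$, because $G$ is simple. Lemma~\ref{lem:growth}, applied to the $D^2$ helpers, shows that $b$ is $(j+2)$-rich at time $\tau$. This contradicts $\tau\in I_j$, so at most $n(D+L)$ indices remain.
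\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Exclude the exceptions in \eqref{eq:deg} and in Lemma~\ref{lem:2rich}, and all the sets $I_j$. In total these are at most $t/5+O(k^2nD)$ indices. For any other index $s$, one of the following holds at time $s$.
\begin{itemize}
\item $k$ is odd. Then $m_s$ is $1$-rich. The vertex $x_s$ is $1$-rich, and hence $(k-2)$-rich.
\item $k$ is even and $x_s$ is $2$-rich. Then $m_s$ is $1$-rich and $x_s$ is $(k-2)$-rich.
\item $k$ is even and $m_s$ is $2$-rich. The vertex $x_s$ is $1$-rich, and hence $(k-3)$-rich.
\end{itemize}
In each case $m_s$ is $i$-rich and $x_s$ is $j$-rich, with $i\in\{1,2\}$ and $i+j=k-1$. Every pair in $B_{K_s}(m_s,i)\times B_{K_s}(x_s,j)$ is at distance at least $k+1$ in $K_s$ and at most $k$ in $H_{s+1}$. By Lemma~\ref{lem:global} there are $O(nD)$ such indices. So $t=O(k^2nD)$, which gives the stated bound.
\end{proof}

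\subsection{From Multiplicative Spanners to $(k,k-1)$-Spanners}

Now $G$ is unweighted. If $k$ is odd or $k=2$, put $d_{\max}=2$ and $r_2=2k$. If $k\ge4$ is even, put $d_{\max}=4$ and
\[
r_2=2k+2,\qquad r_3=4k-1,\qquad r_4=4k .
\]

\begin{algorithm}[h]
\caption{\textsc{Greedy EFT $(k,k-1)$-Spanner}$(G,k,f)$}\label{alg:eft}
$H\gets$ the greedy $f$-EFT $(2k-1)$-spanner of $G$\;
\For{$d=2,\dots,d_{\max}$}{
\ForEach{$m\in V$}{
\ForEach{path $P=(v_0,\dots,v_d)$ in $G$ with $v_1=m$}{
\If{$P$ shares no edge with $H$, and some $F\subseteq E(H)$ with $|F|\le f$ has $\dist_{H-F}(v_0,v_2)>2k$ and $\dist_{H-F}(v_0,v_d)>r_d$}{
add $E(P)$ to $H$\;
}}}}
\Return{$H$}\;
\end{algorithm}

\begin{lemma}[Stretch]\label{lem:eft-stretch}
The output is an $f$-EFT $(k,k-1)$-spanner.
\end{lemma}
\begin{proof}
Fix $F$. Call a path of $G-F$ \emph{fresh} if it shares no edge with the output $H$. We first show that a fresh path $(v_0,\dots,v_d)$ with $2\le d\le d_{\max}$ has $\dist_{H-F}(v_0,v_d)\le r_d$.

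Suppose not. After possibly reversing the path, we have $\dist_{H-F}(v_0,v_2)>2k$. This is immediate for $d=2$. For $d=3$ it follows from $\dist_{H-F}(v_2,v_3)\le2k-1$, and for $d=4$ from the triangle inequality. Both inequalities also held when the path was examined, since $H$ was then no larger. So the path would have been added, a contradiction.

Cut a fresh path of any length $\ell$ into pieces of length $d_{\max}$ and at most one shorter piece. A full piece costs at most $kd_{\max}$. A shorter piece of length $d$ costs at most $kd+k-1$. So the endpoints are within distance $k\ell+k-1$ in $H-F$.

Finally, take any path of length $\ell$ in $G-F$, with $c$ edges in $H$. Removing these edges leaves at most $c+1$ fresh paths. The distance between its endpoints in $H-F$ is thus at most $k(\ell-c)+(c+1)(k-1)+c=k\ell+k-1$.
\end{proof}

Fix $d$, and pass to a clean subsequence $P_1,\dots,P_t$ of the paths added in round $d$, with their fault sets. Let $x_s,m_s,y_s$ be the first three vertices of $P_s$, and let $w_s$ be its last vertex. Then
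\[
\dist_{K_s}(x_s,y_s)>2k,\qquad\dist_{K_s}(x_s,w_s)>r_d,
\]
and the indices with the same $m_s$ are consecutive.

\begin{lemma}\label{lem:bothrich}
For all but $O(knD)$ indices $s$, both $x_s$ and $y_s$ are $j$-rich at time $s$ for every odd $j\le k/2+1$.
\end{lemma}
\begin{proof}
The case $j=1$ follows from \eqref{eq:deg}. Let $j+2\le k/2+1$. Let $I$ be the set of indices $s$ such that $x_s$ and $y_s$ are $j$-rich at time $s$, but some $b_s\in\{x_s,y_s\}$ is not $(j+2)$-rich. It suffices to show that $|I|\le2nD$.

For each $m$, discard the last $D$ indices of $I$ with $m_s=m$, or all of them if there are fewer. Suppose a vertex $b$ equals $b_s$ for $D+1$ remaining indices $s_1<\dots<s_{D+1}=\tau$. The vertices $m_{s_i}$ are distinct, because the paths are edge-disjoint and $G$ is simple. So for $i\le D$, the $D$ discarded indices $s$ with $m_s=m_{s_i}$ lie strictly between $s_i$ and $\tau$.

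For each of these $D^2$ indices, the triangle inequality gives a vertex $z_s\in\{x_s,y_s\}$ with
\[
\dist_{K_s}(b,z_s)>k\ge2j+2 .
\]
By Lemma~\ref{lem:growth}, $b$ is $(j+2)$-rich at time $\tau$, a contradiction. Hence at most $nD$ indices remain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eft}(1)]
Let $\kappa=2\lfloor k/2\rfloor\ge k-1$. Write $\kappa=g+h$ with $g,h$ odd and at most $k/2+1$: take $g=h=\kappa/2$ if $\kappa/2$ is odd, and $\{g,h\}=\{\kappa/2\pm1\}$ otherwise. In every round,
\begin{equation}\label{eq:slack}
r_d\ge2\kappa+3d-4 .
\end{equation}
For $d=2$ this is an equality. For $d=3$ and $d=4$ it reads $4k-1\ge2k+5$ and $4k\ge2k+8$, which hold as $k\ge4$.

Discard the exceptions in Lemma~\ref{lem:bothrich}. Then, for each vertex $w$, discard the first $f+1$ of the other indices with $w_s=w$. Let $s$ be an index that is left. One of the $f+1$ earlier paths ending at $w_s$, say $P_{s'}$, avoids $F_s$. The vertex $y_{s'}$ is $g$-rich at time $s$, and is within distance $d-2$ of $w_s$ in $K_s$. Hence
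\[
B_{K_s}(x_s,h)\times B_{K_s}(w_s,g+d-2)
\]
contains at least $S_hS_g$ pairs.

Put $\ell=\kappa+2d-2\le3k$. Each of these pairs is within distance $\ell$ in $H_{s+1}$. By \eqref{eq:slack}, its distance in $K_s$ exceeds $r_d-(\kappa+d-2)\ge\ell$. So $s$ is $\ell$-new for all of them, and Lemma~\ref{lem:global} leaves $O(nD)$ such indices.

Each round therefore adds $O(knD)$ paths, each with at most four edges. Together with Theorem~\ref{thm:mult} and Lemma~\ref{lem:eft-stretch}, this proves the case $k\ge3$.

For $k=2$, put $D=\lceil2\sqrt{fn}\rceil\ge2f$. Consider a clean subsequence of the added edges, or of the added $2$-paths. By \eqref{eq:deg}, for all but $nD$ indices the first vertex of $P_s$ has at least $D/2$ neighbors in $K_s$. Pair each of them with the last vertex of $P_s$. The index $s$ is $2$-new for these pairs in the case of edges, and $3$-new in the case of $2$-paths. Lemma~\ref{lem:new} gives $t\le nD+18fn^2/D=O(f^{1/2}n^{3/2})$.
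\end{proof}

\section{Conclusions}

Together with \cite{PT26}, our results show that for fixed $k$, and under the girth conjecture, fault-tolerant $(k,k-1)$-spanners have the same extremal size as $(2k-1)$-spanners in all three standard models. We leave the following questions open.
\begin{enumerate}
\item Can the factor $k^3$ in Theorems~\ref{thm:eft} and~\ref{thm:mult} be removed?
\item Can the bound of Theorem~\ref{thm:vft}(1) be attained in time polynomial in both $n$ and $k$?
\item Do the same bounds hold for $2\to2k$ spanners? Our proofs give this only for edge faults with $k$ odd or $k=2$.
\end{enumerate}

\appendix
\section{Efficient Constructions}\label{app:poly}

\begin{proof}[Proof of Theorem~\ref{thm:eft}(2)]
We use the method of Dinitz and Robelle \cite{DR20}. To test whether $f$ edge faults can make $\dist(x,y)>r$ in $H$, greedily pack edge-disjoint $x$--$y$ paths of length at most $r$. If $f+1$ paths are found, no such fault set exists. Otherwise the packed paths form such a fault set, of size at most $rf$.

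Use this test for the initial spanner. In Algorithm~\ref{alg:eft}, run it for both distance conditions, and add $P$ if both runs return a fault set, taking their union as $F$. Every rejection remains justified, so the stretch is unchanged. All fault sets have size at most $6kf$, so the size analysis applies with $6kf$ in place of $f$. There are $O(n^5)$ paths to examine.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vft}(2)]
Let $f'=8(k+1)f$, and output $G$ if $f'>n$. Otherwise define $p$, $\Lambda$, $M$ and clusters with $f'$ in place of $f$. We make two changes to Algorithm~\ref{alg:vft}.

\emph{Finding fault sets.} For each ordered pair $(u,v)$ with $uv\in E\setminus E(H)$, maximize
\[
\sum_{a,b}\Pr\big[u[R']=a,\ v[R]=b\big]\,y_{ab}
\]
subject to $z\ge0$, $z_u=z_v=0$, $\sum_wz_w\le f$, $0\le y_{ab}\le1$, and $y_{ab}\le\sum_{w\in P}z_w$ for every $a$--$b$ path $P$ in $H$ with at most $k$ edges. This linear program has size $n^{O(k)}$.

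If some $F$ with $|F|\le f$ has $\far(u,v,F)>1/4$, the optimum exceeds $1/4$. Conversely, if the optimum exceeds $1/4$, the pairs with $y_{ab}\ge1/8$ have probability more than $1/8$. The set $F'=\{w:z_w\ge\frac1{8(k+1)}\}$ has size at most $f'$ and meets all paths of length at most $k$ between these pairs. So $\far(u,v,F')>1/8$, and we add $uv$. We stop when no optimum exceeds $1/4$. The proof of Lemma~\ref{lem:vft-stretch} then applies unchanged.

\emph{Finding clusters.} Each vertex stores a cluster explicitly, initially a $0$-cluster. It counts as clustered once it stores an $R$-cluster. When an added edge has an unclustered endpoint, charge it to an endpoint $v$ whose stored cluster is shortest, say an $(h-1)$-cluster. Let $W$ be the $(h-1)$-edge prefix of the cluster stored at the other endpoint $u$. Then $W$ satisfies the hypothesis of Lemma~\ref{lem:lateral}:
\begin{itemize}
\item If $u$ is clustered, the proof of Lemma~\ref{lem:one} gives this for $h=R$, and \eqref{eq:prefix} gives it for smaller $h$.
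\item If $u$ is unclustered, then $\dist_{H-F'}(u,v)>k\ge2h-1$. So $\dist_{H-F'}(v,W_{h-1})>h$ whenever $W$ avoids $F'$, and Observation~\ref{obs:avoid} applies.
\end{itemize}
After $2M$ charges at this level, give $v$ the $h$-cluster constructed in Lemma~\ref{lem:lateral}. Using $2M$ edges rather than $M$ leaves a spare factor $2$ in \eqref{eq:cluster} for $j\ge1$. We spend it on rounding all probabilities down to multiples of $1/(2n^R)$ and renormalizing, which keeps the numbers short.

At most $2MRn$ edges are charged, and Lemma~\ref{lem:two} bounds the rest. The total is $O(kf'\Lambda n)=O(k^2f^{1-1/k}n^{1+1/k})$, and each step takes time $n^{O(k)}$.
\end{proof}

\end{document}
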